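\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\Q{\mathcal Q}
\def\N{\mathcal N}
\def\eps{\varepsilon}

\title[Density of states of quasi-periodic media]{Continuity of the density of states for quasi-periodic media in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The integrated density of states of a Schr\"odinger operator on $\R^d$ with a bounded ergodic potential is log-H\"older continuous for $d\le 3$, by a theorem of Bourgain and Klein. We prove that for smooth quasi-periodic potentials this holds in every dimension, at all energies, with no smallness assumption and no arithmetic condition on the frequencies. For Diophantine frequencies, every exponent below the lattice exponent $1$ is allowed. The proof uses a harmonic measure to carry the smallness of eigenvalues from real quasi-momenta to large complex ones, where a complete asymptotic expansion is available. The expansion also yields Landis' conjecture for these potentials. Finally, for arbitrary bounded ergodic potentials in dimensions two and three, the Bourgain--Klein exponents are doubled, up to an iterated logarithm.
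\end{abstract}

\maketitle

\noindent{\footnotesize{\bf AMS subject classifications.} 35J10, 35P20, 47B80; Secondary 31A15, 35B60}

\noindent{\footnotesize{\bf Key words.} Density of states, quasi-periodic potential, log-H\"older continuity, harmonic measure, Landis' conjecture.}

\section{Introduction}

We study how the integrated density of states of a quasi-periodic Schr\"odinger operator on $\R^d$ depends on the energy. On the lattice $\Z^d$ and on the real line, this function is log-H\"older continuous for all bounded ergodic potentials \cite{CS1,CS2}. Its mere continuity in the multidimensional continuum is Problem 14 in Simon's list \cite{Si}, and was proved for $d\le3$ by Bourgain and Klein \cite{BKl}. For $d\ge4$ we know of no result that gives continuity at all energies for quasi-periodic potentials, even for trigonometric polynomials. The aim of this paper is to settle the problem for smooth quasi-periodic potentials in all dimensions.

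Fix $d\ge2$ and $l\ge1$, and give $\T^l=\R^l/2\pi\Z^l$ its normalized Haar measure. For a smooth function $F(\phi)=\sum_{n\in\Z^l}v_ne^{in\cdot\phi}$ and a real $d\times l$ frequency matrix $\Omega$, consider
\begin{equation}\label{operator}
H_\phi=-\Delta+V_\phi,\qquad V_\phi(x)=F(\phi+\Omega^Tx),\qquad x\in\R^d .
\end{equation}
When $F$ is real, the density of states is the positive measure $\N$ on $\R$ defined through the heat kernel by
\begin{equation}\label{dos}
\int_\R e^{-tE}\,d\N(E)=\int_{\T^l}e^{-tH_\phi}(0,0)\,d\phi,\qquad t>0 .
\end{equation}
Its distribution function is the integrated density of states. If $\Omega n\ne0$ for all $n\in\Z^l\setminus\{0\}$, then for each $\phi$ the measure $\N$ is the infinite volume limit of the normalized eigenvalue counting measures of $H_\phi$ on cubes \cite{PF,Sh}. Any potential of the form \eqref{operator} can be rewritten with this property, by restricting $F$ to the closure of the orbit of $\phi$.

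The question we answer is the following.

\medskip
{\it Can $\N$ have an atom? If not, how much mass can it give to the interval $I(E,\eps)=(E-\eps,E+\eps)$?}
\medskip

Given positive numbers $M,M_0,M_1,\dots$, we introduce the class
\[
\Q=\Big\{(F,\Omega):\ |\Omega|\le M,\quad \sum_{n\in\Z^l}(1+|n|)^s|v_n|\le M_s\ \text{ for } s=0,1,\dots\Big\},
\]
where $|\Omega|$ is the operator norm. Every pair $(F,\Omega)$ with $F$ smooth belongs to such a class. We write $c_\Q$ for positive constants that depend on $\Q$ (including $d$ and $l$) and on nothing else. Our first result holds for all frequencies.

\begin{theorem}\label{main}
Let $(F,\Omega)\in\Q$ with $F$ real, and let $\kappa=\frac12(16d+12)^{-l}$. Then
\begin{equation}\label{mainest}
\N\big(I(E,\eps)\big)\le \frac{c_\Q}{|\ln\eps|^{\kappa}}
\end{equation}
for all $E\in[-M,M]$ and $0<\eps\le1/2$. In particular, the integrated density of states is continuous on $\R$.
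\end{theorem}

\begin{remark}
The estimate is uniform in $\Omega$, so it covers Liouville frequencies and periodic potentials of arbitrarily large period. It excludes the quasi-periodic analogue of a flat band: by the standard properties of $\N$ \cite{PF}, a given energy is an eigenvalue of $H_\phi$ only for a null set of phases $\phi$.
\end{remark}

The exponent improves considerably if, for some $\gamma,\sigma>0$,
\begin{equation}\label{dio}
|\Omega n|\ge\gamma|n|^{-\sigma}\qquad\text{for all }n\in\Z^l\text{ with }\Omega n\neq0 .
\end{equation}

\begin{theorem}\label{maindio}
Let $(F,\Omega)\in\Q$ with $F$ real, and assume \eqref{dio}. Then \eqref{mainest} holds for every $\kappa<1$, with a constant depending on $\Q,\gamma,\sigma$ and $\kappa$.
\end{theorem}

\begin{remark}
Condition \eqref{dio} is satisfied by almost every $\Omega$, and by every $\Omega$ with algebraic entries. The Craig--Simon exponent for lattice operators is $1$, while the exponents in \cite{BKl} are $1/4$ for $d=2$ and $1/8$ for $d=3$. Theorem \ref{maindio} therefore also improves on \cite{BKl} in these dimensions. We do not reach the endpoint $\kappa=1$.
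\end{remark}

The restriction $d\le3$ in \cite{BKl} comes from quantitative unique continuation. A solution of a Schr\"odinger equation with a bounded potential cannot decay faster than $e^{-C|x|^{4/3}}$ for every $C$, and for complex potentials the power $4/3$ is optimal \cite{Me,BKe}. Landis' conjecture \cite{KL} asserts that any power larger than $1$ forces the solution to vanish. Our third result proves this for quasi-periodic potentials.

\begin{theorem}\label{landis}
Let $F\in C^\infty(\T^l)$ be real or complex valued, and let $\Omega$ and $\phi$ be arbitrary. Suppose that $H_\phi u=0$ in $\{|x|>r_0\}$ and that $|u(x)|\le Ce^{-|x|^{1+\beta}}$ there, for some $r_0,C,\beta>0$. Then $u=0$.
\end{theorem}

The continuation step of our proof uses no structure of the potential. It has the following consequence in low dimensions.

\begin{theorem}\label{bounded}
Let $d\in\{2,3\}$, and let $\N$ be the density of states of $-\Delta+V$, where $V$ is a real stationary ergodic potential with $|V|\le M$. Then there is $c=c(M)$ such that
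\[
\N\big(I(E,\eps)\big)\le c\left(\frac{\ln|\ln\eps|}{|\ln\eps|}\right)^{1-d/4}
\]
for all $E\in[-M,M]$ and $0<\eps\le e^{-3}$.
\end{theorem}

We make no claim about general bounded, or general almost periodic, potentials when $d\ge4$.

The scheme of the proof is taken from the work of Bao and Triki \cite{BT} on the one-dimensional inverse medium problem. They extend the data holomorphically, with a uniform bound, to a region free of resonances. The two constants theorem then transports smallness from a bounded band of frequencies to high frequencies, where an asymptotic formula applies. In our setting the band is a segment of real quasi-momenta, along which many eigenvalues lie in $I(E,\eps)$, and the high frequencies are quasi-momenta with a large imaginary part.

Two changes are needed. First, we do not know that the operator is invertible at any complex quasi-momentum, so we cannot continue a determinant. We continue instead the product of all but the few smallest singular values. Second, for $d\ge4$ the free symbol is small on a set of frequencies whose volume does not tend to zero. To overcome this we expand to all orders, in an imaginary direction that is not nearly orthogonal to any low harmonic of the potential.

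Several other ingredients have classical sources. Complex quasi-momenta were introduced by Thomas \cite{Th} to exclude flat bands of periodic operators; see \cite{Ku} for their relation to Landis' problem. Subharmonicity arguments in this subject go back to Craig and Simon \cite{CS1,CS2} and Herman \cite{He}. Our approximate solutions are related to the complex geometrical optics solutions of \cite{SU}, and to the perturbation series used for real momenta in \cite{PS,KPS}. The last two papers describe the density of states and the spectrum of multidimensional quasi-periodic operators at high energy, under arithmetic conditions. H\"older continuity is known for certain analytic quasi-periodic operators on lattices \cite{GS,CSZ}. As for Landis' conjecture, it was proved for real bounded potentials on $\R^2$ in \cite{LMNN}, and potentials with periodicity in dimensions two and three are treated in \cite{El}.

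Section \ref{bloch} describes the Bloch matrices at real, complex and high frequencies. Section \ref{cont} contains the continuation argument. Theorems \ref{main} and \ref{maindio} are proved in Section \ref{pmain}, and Theorems \ref{landis} and \ref{bounded} in Sections \ref{plandis} and \ref{pbounded}. The Appendix contains a harmonic measure estimate and an arithmetic lemma.

\section{Properties of the Bloch matrices}\label{bloch}

For $\zeta\in\C^d$ we write $\zeta^2=\sum_j\zeta_j^2$. Let $J$ be a finite or countable set, and let $(\xi_j)_{j\in J}$ be points of $\R^d$ such that each ball contains $\xi_j$ for only finitely many $j$. Let $W$ be a self-adjoint operator on $\ell^2(J)$ with $\|W\|\le a$, where $a\ge1$. We call
\begin{equation}\label{h}
h(k)=\operatorname{diag}\big((k+\xi_j)^2\big)+W,\qquad k\in\C^d,
\end{equation}
a Bloch matrix. Its domain consists of the $u\in\ell^2(J)$ with $\sum|\xi_j|^4|u_j|^2<\infty$. We denote by $\nu(k,t)$ the number of its singular values not exceeding $t$. This is the largest dimension of a subspace on which $\|h(k)u\|\le t\|u\|$. For real $k$ it is the number of eigenvalues in $[-t,t]$.

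Throughout, $\omega\in\R^d$ is a unit vector and $\tau\ge\sqrt{10a}$. We set
\[
\Sigma=\{\xi\in\R^d:\ |(\xi+i\tau\omega)^2|\le4a\}.
\]
Write $\xi=s\omega+r\theta$, with $r\ge0$ and $\theta$ a unit vector orthogonal to $\omega$, so that $d\xi=r^{d-2}\,dr\,ds\,d\theta$. Then
\begin{equation}\label{polar}
(\xi+i\tau\omega)^2=2\tau(r+is)+(r-\tau)^2+s^2-2\tau^2 .
\end{equation}
Taking first the imaginary and then the real part, we obtain
\begin{equation}\label{sigma}
\Sigma\subset\Sigma':=\{\xi:\ |s|\le5a/\tau,\ |r-\tau|\le5a/\tau\},\qquad|\Sigma'|\le c(d,a)\,\tau^{d-4}.
\end{equation}
Moreover $|(\xi+i\tau\omega)^2|\le c(a)$ on $\Sigma'$.

\subsection*{Real frequencies}
Let $(F,\Omega)\in\Q$ and $|E|\le M$, and take $a=1+M+M_0$. With $D=-i\nabla_\phi$, define on $\T^l$ the operator
\[
P(\zeta)=(\zeta+\Omega D)^2+F-E .
\]
For smooth $g$ it satisfies
\begin{equation}\label{lift}
(H_\phi-E)\big[e^{i\zeta\cdot x}g(\phi+\Omega^Tx)\big]=e^{i\zeta\cdot x}\,(P(\zeta)g)(\phi+\Omega^Tx).
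\end{equation}
Let $B_L=\{n\in\Z^l:|n|_\infty\le L\}$, and let $h_L(k)$ be the compression of $P(k)$ to the span of the $e^{in\cdot\phi}$ with $n\in B_L$. For real $F$ and $E$ this is a Bloch matrix, with $J=B_L$, $\xi_n=\Omega n$ and $W_{nn'}=v_{n-n'}-E\delta_{nn'}$. Let $\nu_L$ be its counting function. The next statement is a form of the well-known dual description of the density of states.

\begin{proposition}\label{dual}
If $F$ and $E$ are real, then
\[
\N\big(I(E,\eps)\big)\le\liminf_{L\to\infty}\frac1{(2\pi)^d|B_L|}\int_{\R^d}\nu_L(k,\eps)\,dk .
\]
\end{proposition}

\begin{proof}
Expand the heat kernel in \eqref{dos} in its Duhamel series, insert the Fourier series of $F$, and integrate in $\phi$. The result is
\begin{equation}\label{dyson}
\sum_{p\ge0}(-1)^p\sum_{m}\prod_{j=1}^pv_{m_{j-1}-m_j}\int_{t_0+\dots+t_p=t}\ \int_{\R^d}e^{-\sum_jt_j|k+\Omega m_j|^2}\frac{dk}{(2\pi)^d}.
\end{equation}
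Here $t_j\ge0$, and $m=(m_0,\dots,m_p)$ runs over the sequences in $\Z^l$ with $m_0=m_p=0$. Completing the square shows that the inner integral is at most $(4\pi t)^{-d/2}$. The series therefore converges absolutely, and it is bounded by $(4\pi t)^{-d/2}e^{tM_0}$.

Let $\N_L$ be the eigenvalue counting measure of $h_L(k)+E$, integrated over $k\in\R^d$ and divided by $(2\pi)^d|B_L|$. Its Laplace transform has the same expansion \eqref{dyson}, except that each term is multiplied by the proportion of $n\in B_L$ for which all the points $n+m_j$ lie in $B_L$. These proportions tend to $1$, so the Laplace transforms converge to that of $\N$. All the measures are supported in $[-M_0,\infty)$. Hence $\N_L\to\N$ vaguely, and $\N(I)\le\liminf\N_L(I)$ for every open interval $I$.
\end{proof}

\subsection*{Holomorphic extension}
We return to a general Bloch matrix. The distant sites produce no poles in a large disc of complex frequencies, so they can be eliminated. For $k\in\R^d$ let
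\[
J_0=\{j\in J:|k+\xi_j|\le10\tau\},\qquad J_1=J\setminus J_0,\qquad p(k)=|J_0| .
\]

\begin{proposition}\label{schur}
For each $k\in\R^d$ there is a $p(k)\times p(k)$ matrix $S(z)$, holomorphic in $|z|<3\tau$, with $\|S(z)\|\le200\tau^2$ and the following property. If $\nu_S(z,t)$ is the number of singular values of $S(z)$ not exceeding $t$, then
\begin{equation}\label{compare}
\nu_S(z,t)\le\nu(k+z\omega,t)\le\nu_S(z,4t),\qquad0<t\le1 .
\end{equation}
\end{proposition}

\begin{proof}
Decompose $h=h(k+z\omega)$ into blocks according to $J=J_0\cup J_1$. For $j\in J_1$ and $|z|<3\tau$ we have
\[
\operatorname{Re}\,(k+\xi_j+z\omega)^2\ge49\tau^2-9\tau^2=40\tau^2 .
\]
Since $a\le\tau^2$, a Neumann series shows that $h_{11}^{-1}$ exists, is holomorphic, and has norm at most $1/(39\tau^2)$. Put
\[
S=h_{00}-W_{01}h_{11}^{-1}W_{10}.
\]
Then $\|S\|\le(13\tau)^2+2a\le200\tau^2$.

Suppose that $\|Su_0\|\le t\|u_0\|$. The vector $u=(u_0,-h_{11}^{-1}W_{10}u_0)$ satisfies $hu=(Su_0,0)$, so $\|hu\|\le t\|u\|$. This proves the first inequality.

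Conversely, let $hu=f$ with $\|f\|\le t\|u\|$. Then $u_1=h_{11}^{-1}(f_1-W_{10}u_0)$ has norm at most $2\|u\|/39$, and so $\|u\|\le2\|u_0\|$. Also $Su_0=f_0-W_{01}h_{11}^{-1}f_1$, whence $\|Su_0\|\le2\|f\|\le4t\|u_0\|$. This proves the second inequality.
\end{proof}

\subsection*{High frequency behavior}
We now solve $P(\zeta)g=1$ approximately. In this subsection $F$ may be complex.

Let $b\ge d$ be an integer. We say that $\tau$ is \emph{$b$-admissible} for $(F,\Omega)$ if there exist $R\ge1$ and a real $d\times l$ matrix $\Omega'$ such that, with $R_1=(4b+1)R$,
\begin{itemize}
\item[(A1)] $R_1^{\,l}\le\tau^{1/8}$ and $\sum_{|n|>R}|v_n|\le\tau^{-2b}$;
\item[(A2)] $|\Omega-\Omega'|\le\tau^{-4b-2}$;
\item[(A3)] for each $n\in\Z^l$ with $|n|\le R_1$, either $\Omega'n=0$ or $|\Omega'n|\ge\tau^{-1/4}$.
\end{itemize}
Lemma \ref{admissible} in the Appendix shows that such values of $\tau$ always exist. In the rest of this section and in the next one, $c$ and $\tau_0$ depend only on $\Q$ and $b$.

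\begin{proposition}\label{high}
Let $(F,\Omega)\in\Q$ and $|E|\le M$, and let $\tau\ge\tau_0$ be $b$-admissible. Then, for all $\omega$ outside a subset of the unit sphere of measure at most $c\tau^{-1/8}$, there are functions $g_\xi\in C^\infty(\T^l)$, depending smoothly on $\xi\in\Sigma'$, such that
\begin{equation}\label{highest}
\|g_\xi\|_{L^\infty}\le c\tau^b,\qquad
\sup_{\phi\in\T^l}\int_\Sigma\big|\big(P(\xi+i\tau\omega)g_\xi\big)(\phi)-1\big|^2\,d\xi\le c\tau^{-b}.
\end{equation}
\end{proposition}

\begin{proof}
Put $\eta=\tau^{-b}$ and $\zeta=\xi+i\tau\omega$ with $\xi\in\Sigma'$. Thus $|\zeta|\le c\tau$ and $|\zeta^2|\le c$. We use the Wiener norm $\|f\|_A=\sum_n|\hat f_n|$, which is submultiplicative and dominates the supremum norm. A trigonometric polynomial has degree at most $R$ if its frequencies satisfy $|n|\le R$.

\smallskip
\emph{Step 1: the direction.} By (A1), at most $3^l\tau^{1/8}$ lattice points satisfy $|n|\le R_1$. For a unit vector $e$, the set $\{\omega:|\omega\cdot e|<\tau^{-1/4}\}$ has measure at most $c\tau^{-1/4}$. Outside a set of measure $c\tau^{-1/8}$ we therefore have
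\[
|\omega\cdot\Omega'n|\ge\tau^{-1/4}|\Omega'n|\qquad\text{for all }|n|\le R_1 .
\]
Fix such an $\omega$, and let $q_n=2\zeta\cdot\Omega'n+|\Omega'n|^2$. Since $\operatorname{Im}q_n=2\tau\,\omega\cdot\Omega'n$, condition (A3) gives
\begin{equation}\label{qn}
|q_n|\ge2\tau^{1/2}\qquad\text{if }|n|\le R_1\text{ and }\Omega'n\ne0 .
\end{equation}
This bound holds for all $\xi$ at once.

\smallskip
\emph{Step 2: the expansion.} Let $F_R=\sum_{|n|\le R}v_ne^{in\cdot\phi}$ and $U=\zeta^2+F_R-E$, so that $\|U\|_A\le c$. Then
\[
P':=(\zeta+\Omega'D)^2+F_R-E=K+U,
\]
where $K$ is the Fourier multiplier with symbol $q_n$. Let $\Pi$ be the projection onto the Fourier modes with $\Omega'n=0$. Let $G$ be the multiplier equal to $1/q_n$ on the modes in \eqref{qn} and to zero on all others. On polynomials of degree at most $R_1$ we have $KG=1-\Pi$. Define
\[
\psi_0=1,\qquad\psi_{j+1}=-G(U\psi_j),\qquad\psi=\sum_{j=0}^{4b}\psi_j,\qquad\lambda=\Pi(U\psi).
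\]
For $j\le4b$, the polynomial $U\psi_j$ has degree at most $(j+1)R\le R_1$, and $\|\psi_j\|_A\le c\tau^{-j/2}$. Since $K\psi_0=0$ and $K\psi_{j+1}=-(1-\Pi)U\psi_j$, we find
\begin{equation}\label{quasi}
P'\psi=\lambda+(1-\Pi)U\psi_{4b},\qquad\|(1-\Pi)U\psi_{4b}\|_A\le c\eta^2 .
\end{equation}

\smallskip
\emph{Step 3: the set where $\lambda$ is small.} We have $\|\nabla_\xi U\|_A\le c\tau$. For the modes in \eqref{qn} we also have $|\nabla_\xi q_n^{-1}|=2|\Omega'n|/|q_n|^2\le cR_1/\tau\le c$. Differentiating the recursion gives, by induction, $\|\nabla_\xi\psi_j\|_A\le c\tau^{1/2}$ for $j\le4b$. Now
\[
\lambda=\zeta^2+\Pi F_R-E+\sum_{j=1}^{4b}\Pi(U\psi_j),
\]
and therefore $\|\nabla_\xi(\lambda-\zeta^2)\|_A\le c\tau^{1/2}$.

Fix $\phi$ and $\theta$, and regard $\lambda$ as a function of $z=r+is$ on the square in \eqref{sigma}. By \eqref{polar}, the function $\lambda-2\tau z$ has Lipschitz constant at most $c\tau^{1/2}$. For large $\tau$ this yields
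\[
|\lambda(z)-\lambda(z')|\ge\tau|z-z'| .
\]
The set $\{z:|\lambda(z)|\le t\}$ thus has diameter at most $2t/\tau$, and area at most $4\pi t^2/\tau^2$. Integrating over these level sets, and then in $\theta$, we obtain for every $\phi$
\begin{equation}\label{level}
\int_{\Sigma'}\frac{\eta^4\,d\xi}{(|\lambda|^2+\eta^2)^2}\le c\tau^{d-2}\int_0^\infty\frac{4\eta^4t}{(t^2+\eta^2)^3}\,\frac{t^2}{\tau^2}\,dt\le c\eta^2\tau^{d-4}.
\end{equation}

\smallskip
\emph{Step 4: the approximate solution.} Set
\[
m=\frac{\bar\lambda}{|\lambda|^2+\eta^2},\qquad g_\xi=m\psi .
\]
Then $|m|\le1/\eta$, which gives the first bound in \eqref{highest}. The vector fields $\Omega'D$ annihilate $\lambda$ and $\bar\lambda$. Hence multiplication by $m$ commutes with $P'$, and \eqref{quasi} implies
\[
|P'g_\xi-1|\le\frac{\eta^2}{|\lambda|^2+\eta^2}+c\eta .
\]
The polynomials $\lambda$ and $\psi$ have degree at most $R_1$ and bounded Wiener norm, so $\|g_\xi\|_{C^2(\T^l)}\le cR_1^2\eta^{-3}$. Using (A1) and (A2), we get
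\[
|(P(\zeta)-P')g_\xi|\le\|F-F_R\|_A\|g_\xi\|_{L^\infty}+c\tau|\Omega-\Omega'|\,\|g_\xi\|_{C^2}\le c\eta .
\]
By \eqref{level} and \eqref{sigma}, the integral in \eqref{highest} is at most $c\eta^2\tau^{d-4}$. This is at most $c\tau^{-b}$ because $b\ge d$.
\end{proof}

\section{Continuation from real to high frequencies}\label{cont}

Consider the half disc
\[
\mathbb D_\tau=\{z\in\C:|z|<2\tau,\ \operatorname{Im}z>0\},
\]
with its harmonic measure at the point $i\tau$. Let $w_0$ be the mass of the diameter $[-2\tau,2\tau]$. By Lemma \ref{harmonic}, $w_0>1/3$. Let $\mu$ be the restriction of the harmonic measure to the diameter, divided by $w_0$. It is a probability measure.

The following theorem is the central estimate. It says that small eigenvalues on a band of real frequencies survive as small singular values at a complex frequency.

\begin{theorem}\label{two}
For every Bloch matrix \eqref{h}, every $k\in\R^d$, and all $0<\eps<1$ and $0<\delta\le1$,
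\begin{equation}\label{twoest}
\int\nu(k+t\omega,\eps)\,d\mu(t)\le\nu(k+i\tau\omega,\delta)+3p(k)\,\frac{\ln(200\tau^2/\delta)}{|\ln\eps|}.
\end{equation}
\end{theorem}

\begin{proof}
Put $p=p(k)$ and $n_0=\nu(k+i\tau\omega,\delta)$. By \eqref{compare}, all the counting functions in \eqref{twoest} are at most $p$. We may therefore assume that $n_0<p$.

Let $1\ge s_1(z)\ge\dots\ge s_p(z)$ be the singular values of $S(z)/(200\tau^2)$, and define
\[
\Phi(z)=\sum_{j=1}^{p-n_0}\ln s_j(z)=\ln\Big\|\textstyle\bigwedge^{p-n_0}\dfrac{S(z)}{200\tau^2}\Big\|.
\]
This is the logarithm of the norm of a holomorphic matrix function. It is thus subharmonic in $|z|<3\tau$, and $\Phi\le0$.

By the first inequality in \eqref{compare}, at most $n_0$ singular values of $S(i\tau)$ are less than or equal to $\delta$. Hence
\[
\Phi(i\tau)\ge-p\ln(200\tau^2/\delta).
\]
For $t\in[-2\tau,2\tau]$, the second inequality in \eqref{compare} shows that at least $\nu(k+t\omega,\eps)$ of the numbers $s_j(t)$ are at most $4\eps/(200\tau^2)\le\eps$. Only $n_0$ singular values are omitted from $\Phi$, so
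\[
\Phi(t)\le-\big(\nu(k+t\omega,\eps)-n_0\big)|\ln\eps| .
\]
Since $\Phi\le0$ on the semicircle, the two constants inequality of Lemma \ref{harmonic} gives $\Phi(i\tau)\le w_0\int\Phi\,d\mu$. Combining the last three inequalities proves \eqref{twoest}.
\end{proof}

We next bound the first term on the right of \eqref{twoest}. Let $(e_j)$ be the standard basis of $\ell^2(J)$.

\begin{lemma}\label{count}
Let $k\in\R^d$, $0<\delta\le1$, $h=h(k+i\tau\omega)$ and $J_\Sigma=\{j:k+\xi_j\in\Sigma\}$. Then $\nu(k+i\tau\omega,\delta)\le|J_\Sigma|$. If $J$ is finite, we also have
\begin{equation}\label{countest}
\nu(k+i\tau\omega,\delta)\le\frac83\sum_{j\in J_\Sigma}\ \inf_{g\in\ell^2(J)}\big(\|hg-e_j\|^2+\delta^2\|g\|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $u$ be a unit vector with $\|hu\|\le1$ or $\|h^*u\|\le1$. Outside $J_\Sigma$, the diagonal part in \eqref{h} has modulus larger than $4a$. Therefore
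\begin{equation}\label{mass}
\|u\|_{\ell^2(J\setminus J_\Sigma)}\le\frac{1+a}{4a}\le\frac12 .
\end{equation}
Restriction to $J_\Sigma$ is thus injective on any subspace where $\|hu\|\le\delta\|u\|$. This is the first claim.

Now let $J$ be finite, and put $n_0=\nu(k+i\tau\omega,\delta)$. The singular value decomposition provides orthonormal families $(u^i)_{i\le n_0}$ and $(f^i)_{i\le n_0}$ with $h^*u^i=s_if^i$ and $0\le s_i\le\delta$. By \eqref{mass},
\[
\frac34n_0\le\sum_{j\in J_\Sigma}\sum_i|\langle u^i,e_j\rangle|^2 .
\]
For any $g$ we have $\langle u^i,e_j\rangle=\langle u^i,e_j-hg\rangle+s_i\langle f^i,g\rangle$. By Bessel's inequality, the inner sum is at most $2\|hg-e_j\|^2+2\delta^2\|g\|^2$.
\end{proof}

\begin{theorem}\label{cond}
Let $(F,\Omega)\in\Q$ with $F$ real, let $E\in[-M,M]$, and let $\tau\ge\tau_0$ be $b$-admissible. Then
\begin{equation}\label{condest}
\N\big(I(E,\eps)\big)\le c\left(\frac1{\tau^b}+\frac{\tau^d\ln\tau}{|\ln\eps|}\right),\qquad0<\eps<1 .
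\end{equation}
\end{theorem}

\begin{proof}
Take $\delta=\tau^{-2b}$, and choose $\omega$ for which Proposition \ref{high} holds. Apply Theorem \ref{two} to $h_L$ and integrate over $k\in\R^d$. Lebesgue measure is invariant under $k\mapsto k+t\omega$, and $\int p(k)\,dk\le c\tau^d|B_L|$. Hence
\begin{equation}\label{averaged}
\frac1{|B_L|}\int\nu_L(k,\eps)\,dk\le\frac1{|B_L|}\int\nu_L(k+i\tau\omega,\delta)\,dk+c\,\frac{\tau^d\ln\tau}{|\ln\eps|}.
\end{equation}

For an integer $L_0\ge0$ define
\[
\rho_{L_0}(\xi)=\inf_g\Big(\|P(\xi+i\tau\omega)g-1\|_{L^2(\T^l)}^2+\delta^2\|g\|_{L^2(\T^l)}^2\Big),
\]
where $g$ ranges over the trigonometric polynomials with frequencies in $B_{L_0}$. These functions are upper semicontinuous in $\xi$ and lie between $0$ and $1$. As $L_0\to\infty$ they decrease to the infimum $\rho(\xi)$ taken over all smooth $g$. Proposition \ref{high} and \eqref{sigma} give
\[
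\int_\Sigma\rho(\xi)\,d\xi\le c\tau^{-b}+c\,\delta^2\tau^{2b}\tau^{d-4}\le c\tau^{-b}.
\]

Let $n\in B_{L-L_0}$, and let $g$ have frequencies in $B_{L_0}$. Then $e^{in\cdot\phi}g$ has frequencies in $B_L$, and
\[
P(\zeta)(e^{in\cdot\phi}g)=e^{in\cdot\phi}P(\zeta+\Omega n)g .
\]
Projecting onto $B_L$ can only decrease the norm of the residual. So the infimum in \eqref{countest} at the site $n$ is at most $\rho_{L_0}(k+\Omega n)$. At the other sites it is at most $1$, as one sees by taking $g=0$. Integrating \eqref{countest} in $k$, we obtain
\[
\frac1{|B_L|}\int\nu_L(k+i\tau\omega,\delta)\,dk\le\frac83\int_\Sigma\rho_{L_0}(\xi)\,d\xi+\frac83\,|\Sigma|\,\frac{|B_L\setminus B_{L-L_0}|}{|B_L|}.
\]
Let $L\to\infty$ and then $L_0\to\infty$. The result follows from \eqref{averaged} and Proposition \ref{dual}.
\end{proof}

\begin{remark}
The first term in \eqref{condest} is the error of the high frequency expansion, and it decreases with $\tau$. The second is the cost of the continuation, and it increases with $\tau$. Letting $\eps\to0$ first and then $\tau\to\infty$ through admissible values already shows that $\N$ has no atoms.
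\end{remark}

\section{Proof of Theorems \ref{main} and \ref{maindio}}\label{pmain}

By \eqref{dos}, $\N((-\infty,M+1))\le c_\Q$. It is therefore enough to consider small $\eps$.

For Theorem \ref{main}, take $b=d$ and $\alpha=16d+12$, and define $T$ by
\[
T^{\,d+(d+1)\alpha^l}=|\ln\eps| .
\]
If $\eps$ is small in terms of $\Q$, Lemma \ref{admissible}(i) provides a $d$-admissible $\tau\in[T,T^{\alpha^l}]$. Theorem \ref{cond} gives
\[
\N\big(I(E,\eps)\big)\le c_\Q\left(\frac1{T^d}+\frac{T^{(d+1)\alpha^l}}{|\ln\eps|}\right)=\frac{2c_\Q}{T^d}.
\]
Since $(d-1)\alpha^l\ge d$, we have $d/(d+(d+1)\alpha^l)\ge\frac12\alpha^{-l}$. This proves \eqref{mainest}. As $M$ may be taken arbitrarily large, $\N$ has no atoms on $\R$.

For Theorem \ref{maindio}, choose $b\ge d$ such that $b/(b+d+1)\ge\kappa$, and put
\[
\tau=|\ln\eps|^{1/(b+d+1)} .
\]
For small $\eps$ this value is $b$-admissible, by Lemma \ref{admissible}(ii). Both terms in \eqref{condest} are then at most $\tau^{-b}\le|\ln\eps|^{-\kappa}$. \qed

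\section{Proof of Theorem \ref{landis}}\label{plandis}

Choose a class $\Q$ containing $(F,\Omega)$, and take $E=0$. In this section $c>0$ may depend on all the data, but not on $\tau$ or $\omega$.

Assume that $u\ne0$. By elliptic regularity, $u$ is smooth and its derivatives decay faster than any exponential. The exterior of a ball is connected, so by unique continuation $u(x_0)\ne0$ at some point with $|x_0|>r_0+3$. There are a small ball $B$ centered at $x_0$ and a nonempty open subset $\mathcal C$ of the unit sphere such that
\[
-\omega\cdot x\ge r_0+2\qquad\text{for }x\in B,\ \omega\in\mathcal C .
\]

Fix an integer $b\ge d$ with $b>d/\beta$. By Lemma \ref{admissible}(i) there are arbitrarily large $b$-admissible $\tau$. For each large one we can choose $\omega\in\mathcal C$ such that Proposition \ref{high} holds.

Let $\chi$ be smooth, equal to $0$ near $\{|x|\le r_0\}$ and to $1$ on $\{|x|\ge r_0+1\}$. Set
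\[
\Lambda=\|e^{-\tau\omega\cdot x}\chi u\|_{L^2},\qquad f=\Lambda^{-1}e^{-\tau\omega\cdot x}\chi u,\qquad\Psi=\Lambda^{-1}e^{-\tau\omega\cdot x}H_\phi(\chi u).
\]
Integration over $B$ gives $\Lambda\ge c^{-1}e^{(r_0+2)\tau}$, while $H_\phi(\chi u)$ is supported in $\{|x|\le r_0+1\}$. Hence
\[
\|f\|_{L^2}=1,\qquad\|\Psi\|_{L^1}+\|\Psi\|_{L^2}\le ce^{-\tau}.
\]
For $|x|\ge(2\tau)^{1/\beta}$ we have $|f(x)|\le ce^{-|x|^{1+\beta}/2}$. Applying the Cauchy--Schwarz inequality on the remaining ball, we get
\begin{equation}\label{l1}
\|f\|_{L^1}\le c\tau^{d/(2\beta)} .
\end{equation}

Write $\hat f(\xi)=(2\pi)^{-d/2}\int fe^{i\xi\cdot x}dx$ and $\zeta=\xi+i\tau\omega$. Integrating $H_\phi(\chi u)$ against $e^{i\zeta\cdot x}$ gives $\zeta^2\hat f=\hat\Psi-\widehat{V_\phi f}$. By the definition of $\Sigma$, for large $\tau$,
\begin{equation}\label{outside}
\|\hat f\|_{L^2(\R^d\setminus\Sigma)}\le\frac{a+ce^{-\tau}}{4a}\le\frac12 .
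\end{equation}
For $\xi\in\Sigma$ we integrate against $e^{i\zeta\cdot x}g_\xi(\phi+\Omega^Tx)$ instead. By \eqref{lift},
\[
\int f(x)e^{i\xi\cdot x}\,(P(\zeta)g_\xi)(\phi+\Omega^Tx)\,dx=\int\Psi(x)e^{i\xi\cdot x}g_\xi(\phi+\Omega^Tx)\,dx .
\]
Consequently
\[
|\hat f(\xi)|\le\int|f(x)|\,\big|(P(\zeta)g_\xi)(\phi+\Omega^Tx)-1\big|\,dx+c\tau^be^{-\tau}.
\]
Minkowski's inequality, together with \eqref{highest}, \eqref{l1} and \eqref{sigma}, yields
\[
\|\hat f\|_{L^2(\Sigma)}\le c\tau^{\frac{d}{2\beta}-\frac b2}+c\tau^{b+d}e^{-\tau}.
\]
The right-hand side tends to zero as $\tau\to\infty$. In view of \eqref{outside}, this contradicts $\|\hat f\|_{L^2}=1$. \qed

\section{Proof of Theorem \ref{bounded}}\label{pbounded}

Almost surely, the normalized Dirichlet and Neumann eigenvalue counting functions of $-\Delta+V$ on the cube $(0,L)^d$ both converge to the integrated density of states at its points of continuity \cite{KM,PF}. Fix such a realization.

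Let $J=(2\pi/L)\Z^d$, $\xi_j=j$ and $a=1+2M$. Let $W$ be multiplication by $V-E$ on the cube, written in the Fourier basis. For real $k$, the operator $h(k)+E$ is unitarily equivalent to $-\Delta+V$ on the cube with Bloch boundary conditions of quasi-momentum $k$. Its counting function lies between the Dirichlet and Neumann ones. With $Y_L=[0,2\pi/L)^d$, it follows that
\[
\N\big(I(E,\eps)\big)\le\liminf_{L\to\infty}\ (2\pi)^{-d}\int_{Y_L}\nu(k,\eps)\,dk .
\]

Integrate \eqref{twoest} over $Y_L$, with $\delta=1$ and any $\omega$. The function $\nu$ is $J$-periodic in $k$, and for every measurable $X\subset\R^d$,
\[
\int_{Y_L}\big|\{j:k+\xi_j\in X\}\big|\,dk=|X| .
\]
The first part of Lemma \ref{count} and \eqref{sigma} therefore give
\[
\N\big(I(E,\eps)\big)\le c\left(\tau^{d-4}+\frac{\tau^d\ln\tau}{|\ln\eps|}\right),\qquad\tau\ge\sqrt{10a}.
\]
For small $\eps$, the choice $\tau^4=|\ln\eps|/\ln|\ln\eps|$ proves the theorem. For the remaining values of $\eps$ it suffices to note that $\N((-\infty,M+1))\le c$. \qed

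\section{Appendix}

We begin with the form of the two constants theorem used in Section \ref{cont}.

\begin{lemma}\label{harmonic}
We have $w_0=1-\frac4\pi\arctan\frac12>\frac13$. If $\Phi\le0$ is subharmonic in a neighborhood of $\overline{\mathbb D_\tau}$, then $\Phi(i\tau)\le w_0\int\Phi\,d\mu$.
\end{lemma}

\begin{proof}
The function $1-\frac2\pi\arg\frac{2\tau+z}{2\tau-z}$ is bounded and harmonic in $\mathbb D_\tau$. It equals $1$ on the open diameter and $0$ on the open semicircle, so its value at $i\tau$ is $w_0$. A subharmonic function is bounded above by the integral of its boundary values against harmonic measure \cite[Chapter 4]{Ra}. The semicircle contributes a nonpositive amount to this integral.
\end{proof}

It remains to produce admissible scales. For general frequencies we look for a gap between the harmonics $\Omega n$ that are moderately small and those that are extremely small. The latter are then treated as exact resonances.

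\begin{lemma}\label{admissible}
Let $(F,\Omega)\in\Q$, let $b\ge d$ be an integer, and put $\alpha=16b+12$.
\begin{itemize}
\item[(i)] If $T\ge T_0(\Q,b)$, then at least one of the numbers $T,T^\alpha,\dots,T^{\alpha^l}$ is $b$-admissible.
\item[(ii)] If \eqref{dio} holds, then every $\tau\ge\tau_1(\Q,b,\gamma,\sigma)$ is $b$-admissible.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Put $R=T^{1/(16l)}$ and $\tau_j=T^{\alpha^j}$. Choose an integer $s>32bl\alpha^l$. For large $T$ we have
\[
R_1^{\,l}\le T^{1/8},\qquad\sum_{|n|>R}|v_n|\le M_sR^{-s}\le\tau_l^{-2b}.
\]
So (A1) holds for each of $\tau_0,\dots,\tau_l$.

For $0\le j\le l+1$, let $X_j\subset\R^l$ be the linear span of
\[
A_j=\{n\in\Z^l:\ |n|\le R_1,\ |\Omega n|<2\tau_j^{-1/4}\}.
\]
These are $l+2$ nested subspaces of $\R^l$. Hence $X_j=X_{j+1}$ for some $j\le l$. Let $\tau=\tau_j$, let $\pi_j$ be the orthogonal projection onto $X_j$, and put $\Omega'=\Omega(1-\pi_j)$.

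If $X_j=\{0\}$, then (A2) is trivial. Otherwise choose a basis $n_1,\dots,n_r$ of $X_j$ from $A_{j+1}$. The $n_i$ are integer vectors, so $|n_1\wedge\dots\wedge n_r|\ge1$. By Cramer's rule, the coefficients of a unit vector of $X_j$ in this basis are at most $R_1^{r-1}$ in modulus. Since $\tau_{j+1}^{-1/4}=\tau^{-4b-3}$, we obtain for large $T$
\[
|\Omega-\Omega'|=|\Omega\pi_j|\le2lR_1^{\,l}\tau^{-4b-3}\le\tau^{-4b-2}.
\]
This is (A2).

Finally, let $n\in\Z^l$ with $|n|\le R_1$. If $n\in X_j$, then $\Omega'n=0$. If not, then $n\notin A_j$, and
\[
|\Omega'n|\ge2\tau^{-1/4}-R_1\tau^{-4b-2}\ge\tau^{-1/4}.
\]
This is (A3).

(ii) Take $\Omega'=\Omega$ and $R=\tau^\vartheta$, where $\vartheta=\min\{1/(16l),1/(8\sigma)\}$. For large $\tau$, condition (A1) follows from the bound $M_sR^{-s}$ with $s>2b/\vartheta$. Condition (A3) follows from $\gamma R_1^{-\sigma}\ge\tau^{-1/4}$.
\end{proof}

\end{document}
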